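\documentclass[11pt]{amsart}

\usepackage{amsthm,amsfonts,amsmath,amssymb,mathrsfs,cite}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\eup}{e}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}

\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\A}{\mathrm A}
\newcommand{\C}{\mathrm C}
\newcommand{\D}{\mathrm D}
\newcommand{\E}{\mathrm E}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\p}{\mathfrak p}
\newcommand{\Adm}{\mathscr A}
\newcommand{\RC}{\mathscr R}

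\begin{document}

\title[Rogers--Ramanujan identities for all standard modules]
{Rogers--Ramanujan identities for all standard modules of affine
Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The character of every standard module of every affine Kac--Moody algebra,
untwisted or twisted, is expressed as a subtraction-free finite sum of
multiple series of Andrews--Gordon type. Principal specialisation then
attaches a Rogers--Ramanujan-type identity to each such module.
One rule covers all types, levels and highest weights: the sum runs over
rigged configurations, with riggings bounded below in terms of the highest
weight, in which no subconfiguration has negative energy.
The same rule gives the characters of principal subspaces and of
level-restricted spaces of coinvariants in all untwisted types.
\end{abstract}

\maketitle

\section{Introduction}

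Write $(a;q)_n=(1-a)\cdots(1-aq^{n-1})$ and $(q)_n=(q;q)_n$, with
$1/(q)_n=0$ for $n<0$. The Rogers--Ramanujan (RR) identities
\[
\sum_{n\geq 0}\frac{q^{n^2}}{(q)_n}=\frac{1}{(q,q^4;q^5)_{\infty}},\qquad
\sum_{n\geq 0}\frac{q^{n^2+n}}{(q)_n}=\frac{1}{(q^2,q^3;q^5)_{\infty}}
\]
form the case $k=1$ of the Andrews--Gordon (AG) identities \cite{Andrews74}
\begin{equation}\label{Eq_AG}
\sum_{n_1\geq\dots\geq n_k\geq 0}
\frac{q^{n_1^2+\cdots+n_k^2+n_{l+1}+\cdots+n_k}}
{(q)_{n_1-n_2}\cdots(q)_{n_{k-1}-n_k}(q)_{n_k}}
=\frac{(q^{l+1},q^{2k+2-l},q^{2k+3};q^{2k+3})_{\infty}}{(q)_{\infty}},
\end{equation}
where $0\leq l\leq k$. Up to a simple factor, these products are principally
specialised characters of standard (that is, integrable highest-weight)
modules of $\A_1^{(1)}$ \cite{LM78}. Every standard module of every affine
Kac--Moody algebra supplies such a product, and it is an old problem to find
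a sum side to go with it. Warnaar \cite{Warnaar13}, see also \cite{GOW16},
found Hall--Littlewood sum sides for specialised characters of
$\A_{2n}^{(2)}$, $\C_n^{(1)}$ and $\D_{n+1}^{(2)}$ in arbitrary rank, the
highest weight being a multiple of the fundamental weight at an end of the
Dynkin diagram.

Much more is known for special highest weights. Lepowsky and Primc
\cite{LP85} wrote all characters of $\A_1^{(1)}$ as series of AG type, also
called fermionic formulas. Kuniba, Nakanishi and Suzuki \cite{KNS93}
conjectured an analogue for the weight $k\La_0$ in every untwisted type.
After work of Feigin and Stoyanovsky \cite{FS94} and Georgiev
\cite{Georgiev96}, this was proved by Butorac, Ko\v zi\'c and Primc
\cite{BKP21}, who allow the weights $k_0\La_0+k_j\La_j$ with $\La_j$ of level
one. Twisted analogues for multiples of one fundamental weight are given in
\cite{OT23,Takenaka23}. Identities of a different shape are known for
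$\A_2^{(1)}$ \cite{ASW99,Warnaar23} and for certain balanced weights of
$\A_n^{(1)}$ \cite{HLO26}. For general weights of $\A_n^{(1)}$, Ardonne, Kedem
and Stone \cite{AKS06} obtained fermionic formulas by inverting a matrix of
Kostka polynomials, which destroys positivity. Perfect crystals give positive
formulas for general weights, see \cite{Han26} for recent results in the
classical types, but as sums over coloured partitions.

Here we solve the problem for all affine types and all dominant weights.

Let $\g$ be a simple Lie algebra of rank $r$, with simple roots $\alpha_a$
and highest root $\theta$, and normalise the invariant form by
$(\theta|\theta)=2$. Put $t_a=2/(\alpha_a|\alpha_a)$ and
$\alpha_a^{\vee}=t_a\alpha_a$, and let $Q$ and $Q^{\vee}$ be the root and
coroot lattices. For a weight $\la$ write $\la_a=(\la|\alpha_a^{\vee})$.
The standard modules $L(\La)$ of level $k\geq 1$ of the untwisted affine
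algebra $\hat{\g}$ have highest weights $\La=k\La_0+\la$, where $\la$ is
dominant and $(\la|\theta)\leq k$. We set $q=\eup^{-\delta}$, with $\delta$
the null root.

A \emph{string} is a triple $s=(a,i,x)$ of a colour $a\in\{1,\dots,r\}$, a
length $i\geq 1$ and a rigging $x\in\Z$. Its \emph{type} is $(a,i)$.
A (rigged) \emph{configuration} is a finite multiset $J$ of strings. For
strings $s,s'$ of types $(a,i)$ and $(b,j)$ let
\[
B(s,s')=(\alpha_a|\alpha_b)\min(t_bi,t_aj),
\]
and define
\[
\wt J=\sum_{(a,i,x)\in J}i\alpha_a,\qquad
B(J)=\frac12\sum_{s,s'\in J}B(s,s'),\qquad
E(J)=B(J)+\sum_{(a,i,x)\in J}x.
\]
We call $E(J)$ the \emph{energy} of $J$. A configuration $J$ is
\emph{$\la$-admissible} if
\begin{equation}\label{Eq_adm}
x\geq-\la_a\ \text{ for all }(a,i,x)\in J,\qquad\text{and}\qquad
E(S)\geq 0\ \text{ for all }S\subseteq J.
\end{equation}
Let $\Adm^{<}$ and $\Adm^{\leq}$ be the sets of $\la$-admissible
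configurations all of whose strings satisfy $i<t_ak$ and $i\leq t_ak$,
respectively. Finally, for $\gamma\in Q^{\vee}$ let
\[
T(J,\gamma)=\eup^{-\wt J-k\gamma}\,
q^{E(J)+(\gamma|\wt J-\la)+k(\gamma|\gamma)/2}.
\]

\begin{theorem}[Untwisted types]\label{Thm_Main}
For every simple Lie algebra $\g$ and every standard $\hat{\g}$-module of
level $k\geq 1$,
\begin{equation}\label{Eq_main}
\eup^{-\La}\ch L(\La)=\frac{1}{(q)_{\infty}^r}
\sum_{J\in\Adm^{<}}\sum_{\gamma\in Q^{\vee}}T(J,\gamma).
\end{equation}
\end{theorem}

For the twisted algebras one keeps only the symmetric terms. Let $\g$ be
simply laced and $\sigma$ a diagram automorphism of $\g$, extended to the
affine diagram by $\sigma(0)=0$. For a $\sigma$-orbit $O$ of nodes put
$\bar{\alpha}_O=s_O\sum_{a\in O}\alpha_a$, where $s_O=2$ if $O$ is a pair of
adjacent nodes and $s_O=1$ otherwise. The $\bar{\alpha}_O$ are the simple
roots of an affine algebra $\bar{\g}$. For $\sigma\neq 1$ the correspondence
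is
\[
\begin{array}{c|ccccc}
\g & \A_{2n} & \A_{2n-1} & \D_{n+1} & \E_6 & \D_4\ (\sigma^3=1)\\ \hline
\bar{\g} & \A_{2n}^{(2)} & \D_{n+1}^{(2)} & \A_{2n-1}^{(2)} & \E_6^{(2)} &
\D_4^{(3)}\rule{0pt}{13pt}
\end{array}
\]
so that every twisted algebra occurs. A dominant weight $\bar{\La}$ of
$\bar{\g}$ corresponds to the $\sigma$-invariant weight $\La=k\La_0+\la$ of
$\hat{\g}$ with
$\ip{\La}{\alpha_a^{\vee}}=\ip{\bar{\La}}{\bar{\alpha}_O^{\vee}}$ for
$a\in O$. Let $\Pi=\prod_O(q^{\abs{O}};q^{\abs{O}})_{\infty}$, the product
being over the orbits in $\{1,\dots,r\}$.

\begin{theorem}[Twisted types]\label{Thm_Twisted}
For every nontrivial standard module of a twisted affine algebra $\bar{\g}$,
\begin{equation}\label{Eq_twisted}
\eup^{-\bar{\La}}\ch L(\bar{\La})=\frac{1}{\Pi}
\sum_{\substack{J\in\Adm^{<}\\ \sigma J=J}}\,
\sum_{\substack{\gamma\in Q^{\vee}\\ \sigma\gamma=\gamma}}T(J,\gamma).
\end{equation}
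\end{theorem}

In both theorems the sum over the riggings can be carried out without
introducing signs. To state the result once only, we allow $\sigma=1$ for
arbitrary $\g$, in which case $\bar{\g}=\hat{\g}$. Let $\mathscr{O}$ be the
set of $\sigma$-orbits of types $(a,i)$ with $i<t_ak$, and put
$q_o=q^{\abs{o}}$ for $o\in\mathscr{O}$. For
$n\in\Z_{\geq 0}^{\mathscr{O}}$ let $B(n)$ and $\wt n$ be the values of $B$
and $\wt$ on a configuration with $n_o$ strings of each type in $o$. Thus $B$
is a positive definite quadratic form, which depends on $\bar{\La}$ only
through $k$.

\begin{corollary}[RR and AG identities for all standard modules]\label{Cor_RR}
For every nontrivial standard module $L(\bar{\La})$ of every affine algebra
$\bar{\g}$ there is an explicit finite list of triples
$(m_h,c_h,e_h)\in\Z_{\geq 0}^{\mathscr{O}}\times\Z^{\mathscr{O}}\times\Z$,
described in Section~\ref{Sec_heads}, such that
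\begin{equation}\label{Eq_multisum}
\eup^{-\bar{\La}}\ch L(\bar{\La})=\frac{1}{\Pi}\sum_h\sum_{n,\gamma}
\frac{\eup^{-\wt n-k\gamma}\,
q^{B(n)+c_h\cdot n+e_h+(\gamma|\wt n-\la)+k(\gamma|\gamma)/2}}
{\prod_{o\in\mathscr{O}}(q_o;q_o)_{n_o-m_{h,o}}},
\end{equation}
where $n\in\Z_{\geq 0}^{\mathscr{O}}$ and $\gamma=\sigma\gamma\in Q^{\vee}$.
When every $\eup^{-\bar{\alpha}_O}$ is set equal to $u$, this subtraction-free
series becomes the product
\begin{equation}\label{Eq_product}
\prod_{\alpha}\bigg(\frac{1-u^{\ip{\bar{\La}+\rho}{\alpha}}}
{1-u^{\ip{\rho}{\alpha}}}\bigg)^{\mult(\alpha)}
\end{equation}
over the positive coroots of $\bar{\g}$, with $\rho$ its Weyl vector.
\end{corollary}

Already for $\A_1^{(1)}$ the series \eqref{Eq_multisum} is that of
\cite{LP85} rather than \eqref{Eq_AG}. The sum in \eqref{Eq_AG} is the
character of a subspace, and this too generalises. Let
$\g=\n_-\oplus\h\oplus\n_+$, with Chevalley generators $e_a,f_a$. For
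$y\in\g$ write $y[j]=y\otimes t^j$ and $y(z)=\sum_j y[j]z^{-j-1}$. Let
$V(\la)$ be the irreducible $\g$-module with highest weight vector $v$, and
put $\hat{\n}_-=\n_-[t,t^{-1}]$. In the convention of \cite{AKS06}, the
principal subspace of $L(\La)$ is $P(\La)=U(\hat{\n}_-)v$. It is a quotient of
$M=U(\hat{\n}_-)\otimes_{U(\n_-[t])}V(\la)$, where $t\n_-[t]$ annihilates
$V(\la)$.

\begin{theorem}[Principal subspaces]\label{Thm_Principal}
For $\g$ and $\La$ as in Theorem~\ref{Thm_Main},
\[
\eup^{-\La}\ch P(\La)=\sum_{J\in\Adm^{\leq}}\eup^{-\wt J}q^{E(J)}.
\]
The kernel of $M\to P(\La)$ is generated by the coefficients of
$f_a(z)^{t_ak+1}M$ for $1\leq a\leq r$.
\end{theorem}

For $\g=\mathfrak{sl}_2$ and $\la_1=l$, condition \eqref{Eq_adm} reduces to
$x\geq-\min(i,l)$, and setting $\eup^{-\alpha_1}=q$ gives the left-hand side
of \eqref{Eq_AG}.

The three theorems are deduced from an identity between polynomials. For a
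dominant weight $\mu$ of $\g$, call $J$ \emph{$\mu$-bounded} if
\begin{equation}\label{Eq_bounded}
x\leq\mu_a-\sum_{s'\in J}B(s,s')\qquad\text{for all }s=(a,i,x)\in J.
\end{equation}
Let $\RC(\mu,\la)$ be the set of $\la$-admissible, $\mu$-bounded
configurations with $\wt J=\la+\mu$. Put
$\p=\n_+[t^{-1}]\oplus t^{-1}\h[t^{-1}]$, and use the subscript $(\kappa,d)$
for the subspace of $\g$-weight $\kappa$ and degree $d$, where $\deg v=0$ and
$\deg y[j]=-j$.

\begin{theorem}[Finite form]\label{Thm_Finite}
For $\g$ and $\La$ as in Theorem~\ref{Thm_Main} and $\mu$ dominant,
\begin{equation}\label{Eq_finite}
\sum_d\dim\big(L(\La)/\p L(\La)\big)_{-\mu,d}\,q^d
=\sum_{J\in\RC(\mu,\la)\cap\Adm^{\leq}}q^{E(J)}.
\end{equation}
\end{theorem}

Kato and Loktev \cite{KL19} identify the left-hand side with a
level-restricted Kostka polynomial for a product of fundamental
Kirillov--Reshetikhin crystals. For $\la=0$ the right-hand side is, up to
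normalisation, the fermionic form conjectured for these polynomials in
\cite{HKOTY99}. In type $\A$, formulas for arbitrary $\la$ were obtained by
Schilling and Shimozono \cite{SS01} by inclusion--exclusion over tableaux.

Several of our tools are borrowed. The filtration of correlation functions by
clusters of variables, and the limit in which the longest strings become
infinitely many, are due to Feigin and Stoyanovsky \cite{FS94}. We use that
filtration as in \cite{AK07,AKS06}. The crystal operators on configurations
are Schilling's \cite{Schilling06}, and the passage to twisted types rests on
\cite{FSS96}. The new ingredients are the energy condition in \eqref{Eq_adm},
and the use of lowest instead of highest weight configurations. It is on
these that the level restriction becomes a bound on the lengths of strings.

Section~\ref{Sec_RC} contains the combinatorics, including the deduction of
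Corollary~\ref{Cor_RR} and an example. Theorem~\ref{Thm_Finite} is proved in
Section~\ref{Sec_Pf}, and
Theorems~\ref{Thm_Main}, \ref{Thm_Twisted} and \ref{Thm_Principal} in
Section~\ref{Sec_Pf2}.

\section{Rigged configurations}\label{Sec_RC}

\subsection{The energy condition}\label{Sec_heads}

For a configuration $J$ and real $u\geq 0$ let $\beta_J(u)\in Q^{\vee}$ be the
sum of $\alpha_a^{\vee}$ over the strings $(a,i,x)\in J$ with $i>t_au$. Then
\begin{equation}\label{Eq_integral}
\wt J=\int_0^{\infty}\beta_J(u)\,du,\qquad
B(J)=\frac12\int_0^{\infty}\big(\beta_J(u)\big|\beta_J(u)\big)\,du.
\end{equation}
In particular $B$ is a positive definite form in the multiplicities of any
finite set of types. Note also that $B(s,s)=2i$ if $s$ has length $i$.

Call a string \emph{full} if $i=t_ak$. For a full string $s$ of colour $a$
and a string $s'$ of type $(b,j)$ with $j\leq t_bk$,
\begin{equation}\label{Eq_full}
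B(s,s')=j(\alpha_a^{\vee}|\alpha_b).
\end{equation}
Full strings play no part in the energy condition, by the next lemma.

\begin{lemma}\label{Lem_short}
Let $S$ be a configuration whose strings satisfy $x\geq-\la_a$. Suppose that
$E(S)<0$ and that all proper subconfigurations have nonnegative energy. Then
$i<t_a(\la|\theta)$ for every $(a,i,x)\in S$.
\end{lemma}

\begin{proof}
Write $\theta=\sum_a\theta_a\alpha_a^{\vee}$. Let $U\subseteq S$ consist of
the $\theta_a$ longest strings of each colour $a$, or of all of them if there
are fewer. In the basis of simple coroots, $\beta_U(u)$ is the coordinatewise
minimum of $\beta_S(u)$ and $\theta$. If $\alpha_b^{\vee}$ occurs in
$\beta_{S\setminus U}(u)$, then the $b$th coordinate of $\beta_U(u)$ is
$\theta_b$, so that
$(\beta_U(u)|\alpha_b^{\vee})\geq(\theta|\alpha_b^{\vee})\geq 0$.
By \eqref{Eq_integral} it follows that $B(S)\geq B(S\setminus U)+B(U)$.

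Let $\ell$ be the largest value of $i/t_a$ on $S$. Since $Q^{\vee}$ is an
even lattice and $\beta_U(u)\neq 0$ for $u<\ell$, we have $B(U)\geq\ell$. The
riggings of $U$ add up to at least $-\sum_a\theta_a\la_a=-(\la|\theta)$.
Hence
\[
0>E(S)\geq E(S\setminus U)+\ell-(\la|\theta)\geq\ell-(\la|\theta).\qedhere
\]
\end{proof}

Because $(\la|\theta)\leq k$, the set $\Adm^{\leq}$ therefore consists of the
unions of a member of $\Adm^{<}$ with an arbitrary multiset of full strings
satisfying $x\geq-\la_a$.

We now deduce Corollary~\ref{Cor_RR} from Theorems~\ref{Thm_Main} and
\ref{Thm_Twisted}. Consider configurations whose strings satisfy $i<t_ak$ and
$x\geq-\la_a$. Their energy is a positive definite quadratic form in the
multiplicities, plus a linear form, plus $\sum(x+\la_a)$. So only finitely
many have negative energy. Choose $D\geq 1$ such that each of these has at
most $D$ strings, all with $x+\la_a<D$.

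Define the \emph{head} of $J$ by discarding the strings with $x+\la_a\geq D$,
and then keeping, in each type, only the $D$ strings of lowest rigging, or
all of them if there are fewer. Suppose that $S\subseteq J$ has negative
energy. Replacing its strings by the lowest ones of the same types in $J$
gives a subconfiguration of the head which again has negative energy. Hence
$J$ is $\la$-admissible if and only if its head is.

The index $h$ in \eqref{Eq_multisum} runs over the finitely many
$\sigma$-invariant, $\la$-admissible heads. For $(a,i)\in o$ let $m_{h,o}$ be
the number of strings of type $(a,i)$ in $h$. Let $c=D-\la_a$ if
$m_{h,o}<D$, and otherwise let $c$ be the largest rigging of this type in
$h$. The configurations with head $h$ arise by adding to $h$ arbitrary
strings of each type with riggings at least $c$. For $\sigma$-invariant
configurations with $n_o$ strings of each type in $o$, the added riggings
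have generating function
\[
q_o^{c(n_o-m_{h,o})}\big/(q_o;q_o)_{n_o-m_{h,o}}.
\]
This gives \eqref{Eq_multisum}, with $c_{h,o}=\abs{o}c$ and with $e_h$ equal
to the sum of the riggings of $h$ minus $c_h\cdot m_h$. The product
\eqref{Eq_product} is the principal specialisation formula
\cite[Chapter~10]{Kac90}.

\medskip

The list of heads is usually far from minimal. For example, let $\g$ be
simply laced and $\la=\theta$. By Lemma~\ref{Lem_short} a minimal
configuration $S$ of negative energy has only strings of length one, so that
with $\beta=\wt S$,
\[
E(S)=\tfrac12(\beta-\theta|\beta-\theta)-1+\sum_{(a,1,x)\in S}(x+\la_a).
\]
There is thus a single forbidden pattern, formed by $\theta_a$ copies of
$(a,1,-\la_a)$ for every $a$. For $k=2$, and with
$1/(q)_{\beta}=\prod_a1/(q)_{n_a}$ for $\beta=\sum_an_a\alpha_a$,
Theorem~\ref{Thm_Main} becomes
\[
\sum_d\dim L(\La)_{\kappa,d}\,q^d
=\frac{q^{(\kappa|\kappa)/4-1}}{(q)_{\infty}^r}
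\sum_{\beta\in\theta-\kappa+2Q}q^{(\beta-\theta|\beta-\theta)/4}
\bigg(\frac{1}{(q)_{\beta}}-\frac{1}{(q)_{\beta-\theta}}\bigg).
\]
The bracket counts the riggings that avoid the pattern. For $\E_8$ and
$\kappa=0$ the series begins $8+184q+\cdots$, in agreement with the
zero-weight multiplicities of $\g$ and $(\g\otimes\g)/V(2\theta)$.

\subsection{Crystal operators}

Fix a colour $a$. For a configuration $S$ and $j\geq 0$ put
\[
b_S(j)=\sum_{s\in S}B\big((a,j),s\big).
\]
The contribution of a string of another colour is convex in $j$, and that of
a string of type $(a,i)$ is $2\min(i,j)$. Therefore
\begin{equation}\label{Eq_convex}
\parbox{0.8\textwidth}{$b_S$ is convex on $[i',i]$ if $S$ has no string of
colour $a$ with length strictly between $i'$ and $i$.}
\end{equation}
It is convenient to regard every configuration as containing a dummy string
$(a,0,0)$.

Let $x\leq 0$ be the smallest rigging of colour $a$ in $J$. If $x=0$, then
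$\tilde{e}_aJ$ is undefined. Otherwise $\tilde{e}_a$ replaces a shortest
string $(a,i,x)$ with this rigging by $(a,i-1,x+1)$, and adds
\begin{equation}\label{Eq_shift}
B\big((a,i),s\big)-B\big((a,i-1),s\big)
\end{equation}
to the rigging of every other string $s$. This keeps the difference of the
two sides of \eqref{Eq_bounded} fixed for those strings. The operator
$\tilde{f}_a$ replaces a longest string $(a,i,x)$ with rigging $x$ by
$(a,i+1,x-1)$, again keeping these differences fixed for the other strings.
It is undefined if the result is not $\mu$-bounded. Call $J$ \emph{highest}
if all its riggings are nonnegative.

The local Weyl module $W(\mu)$ is the finite-dimensional graded
$\g[t^{-1}]$-module generated by a vector $w$ of weight $\mu$, subject to
$\p w=0$ and $f_a^{\mu_a+1}w=0$. We need two known results.
\begin{enumerate}
\item[(R1)] The configurations generated by the $\tilde{e}_a$ and
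$\tilde{f}_a$ from a highest $\mu$-bounded configuration $J_0$ form a copy of
the crystal of $V(\mu-\wt J_0)$, in which $J$ has weight $\mu-\wt J$. This is
proved in \cite{Schilling06} for simply-laced $\g$ and in \cite{SS15} in
general.
\item[(R2)] The multiplicity $[W(\mu):V(\kappa)]$ equals the number of highest
$\mu$-bounded configurations with $\mu-\wt J_0=\kappa$. Indeed, as a
$\g$-module $W(\mu)$ is a tensor product of fundamental Kirillov--Reshetikhin
modules \cite{FL07,Naoi12}, and for such products the statement is the
combinatorial Kirillov--Reshetikhin formula \cite{AK07,DFK08}.
\end{enumerate}

\begin{lemma}\label{Lem_raise}
Let $J$ be $\mu$-bounded, with $E(S)\geq 0$ for all $S\subseteq J$. Suppose
that its smallest rigging $x$ of colour $a$ is negative. Then $\tilde{e}_aJ$
is again $\mu$-bounded with no subconfiguration of negative energy. Its
smallest rigging of colour $a$ is $x+1$, and $\tilde{f}_a\tilde{e}_aJ=J$.
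\end{lemma}

\begin{proof}
Let $p=(a,i,x)$ be the string that is shortened. Since $E(\{p\})=i+x\geq 0$,
the case $i=1$ forces $x=-1$, and $p$ then becomes the dummy string. The
other strings of colour $a$ have new riggings at least $x+2$ if their length
is at least $i$, and at least $x+1$ if they are shorter. This proves the last
two assertions.

Next consider the energy. For $S\subseteq J$ write $E'(S)$ for the energy of
the corresponding subconfiguration of $\tilde{e}_aJ$. If $p\in S$, then
$E'(S)=E(S)$, because the changes in the riggings cancel the change in
$B(S)$. If $p\notin S$, then
\[
E'(S)=E(S)+\Delta,\qquad\Delta=b_S(i)-b_S(i-1),
\]
and we may assume that $\Delta\leq-1$. Let $s'=(a,i',x')$ be a longest string
of colour $a$ in $S$ with $i'<i$, possibly the dummy. By the choice of $p$ we
have $x'\geq x+1$. Let $S^{\ast}\subseteq J$ be obtained from $S$ on
replacing $s'$ by $p$. Using \eqref{Eq_convex},
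\begin{align*}
E(S^{\ast})-E(S)&=b_S(i)-b_S(i')+(i-i')+(x-x')\\
&\leq(i-i')(\Delta+1)-1\leq\Delta.
\end{align*}
Hence $E'(S)\geq E(S^{\ast})\geq 0$.

It remains to check \eqref{Eq_bounded} for the new string when $i\geq 2$. Put
$\pi(j)=\mu_a\min(j,1)-b_J(j)$. Shortening $p$ does not change $\pi(i-1)$, so
we must show that $\pi(i-1)\geq x+1$. Let now $(a,i',x')$ be a longest string
of colour $a$ in $J$ with $i'<i$, possibly the dummy. Then
$\pi(i')\geq x'\geq x+1$ and $\pi(i)\geq x$. By \eqref{Eq_convex}, $\pi$ is
concave on $[i',i]$, so the integer $\pi(i-1)$ exceeds $x$.
\end{proof}

\begin{proposition}\label{Prop_count}
For dominant $\la$ and $\mu$ we have
$\abs{\RC(\mu,\la)}\leq[W(\mu):V(\la)^{\ast}]$.
\end{proposition}

\begin{proof}
Let $J\in\RC(\mu,\la)$. Repeated use of Lemma~\ref{Lem_raise} leads from $J$
to a highest $\mu$-bounded configuration $J_0$, and each step is undone by
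some $\tilde{f}_a$. So $J$ lies in the crystal generated by $J_0$, where it
has weight $-\la$. By the same lemma, the number $\varepsilon_a$ of times
that $\tilde{e}_a$ can be applied to $J$ is minus the smallest rigging of
colour $a$. Thus $\varepsilon_a\leq\la_a$. By (R1), the number of times that
$\tilde{f}_a$ can be applied is $\varepsilon_a-\la_a\leq 0$. Hence $J$ is the
lowest weight element of this crystal, which must be the crystal of
$V(\la)^{\ast}$. In particular $J$ is determined by $J_0$, and (R2) completes
the proof.
\end{proof}

\section{Proof of Theorem~\ref{Thm_Finite}}\label{Sec_Pf}

\subsection{Correlation functions}

Let $N$ be the $\hat{\g}$-module of level $k$ induced from $V(\la)$, on which
$t\g[t]$ acts by zero. By the Poincar\'e--Birkhoff--Witt theorem,
$U(\hat{\n}_-)v\subseteq N$ is a copy of $M$, and
\begin{equation}\label{Eq_PBW}
N=M\oplus t^{-1}(\h\oplus\n_+)[t^{-1}]N.
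\end{equation}
All linear functionals below are supported in finitely many degrees.

Let $\phi$ be a functional on $M$ supported in weight $\la-\beta$, where
$\beta=\alpha_{a_1}+\cdots+\alpha_{a_n}$. By locality, the series
\[
F(z_1,\dots,z_n)=\phi\big(f_{a_1}(z_1)\cdots f_{a_n}(z_n)v\big)
\]
is the expansion in $\abs{z_1}\gg\cdots\gg\abs{z_n}$ of a rational function.
Reordering the currents gives other expansions of the same function. It is
symmetric in the variables of each colour, and has poles only at $z_j=0$ and
where two variables of adjacent colours coincide. It determines $\phi$, since
the $f_a[j]$ generate $\hat{\n}_-$.

A \emph{shape} $\nu$ is a multiset of types of total weight $\beta$. We call
its members rows, and give each row $s=(a,i)$ a variable $y_s$. Setting the
variables of $F$ equal in groups gives the rational function
\[
F_{\nu}(y)=\phi\bigg(\prod_{s=(a,i)\in\nu}f_a(y_s)^i\,v\bigg).
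\]
Say that $\nu$ is \emph{restricted} if $i\leq t_ak$ for all its rows. Define
the \emph{height} of $\nu$ to be $\sum i^2$, summed over the rows, if $\nu$
is restricted, and $n^2+\sum i^2$ if it is not. The restricted shapes are
those of height at most $n^2$.

Fix an orientation of the Dynkin diagram and let
\[
\Delta_{\nu}=\prod_{\{s,s'\}}(y_s-y_{s'})^{B(s,s')},
\]
the product being over pairs of distinct rows. Rows of adjacent colours are
taken in the order given by the orientation; for all other pairs the exponent
is even. For a configuration $J$ of shape $\nu$, let $m_J$ be the sum of the
distinct monomials obtained from $\prod_sy_s^{x_s}$ by permuting rows of equal
type, where $x_s$ is the rigging of $s$.

\begin{lemma}\label{Lem_leading}
Let $\phi$ be supported in degree $d$, and suppose that $F_{\nu'}=0$ for all
shapes $\nu'$ of greater height than $\nu$. Then $F_{\nu}/\Delta_{\nu}$ is a
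linear combination of the $m_J$, with $J$ a $\la$-admissible configuration of
shape $\nu$ and $E(J)=d$.
\end{lemma}

\begin{proof}
We first show that $G=F_{\nu}/\Delta_{\nu}$ is a Laurent polynomial. Let
$s=(a,i)$ and $s'=(b,j)$ be two rows, and let all other rows have generic
variables.

Suppose that $a=b$ and $j\leq i$. Let $F_p$ be the function obtained by
setting $p$ of the $i+j$ variables in question equal to $y'$, and the others
equal to $y$. By Taylor's formula and symmetry, the coefficient of $(y'-y)^m$
in $F_p$ has the form $\sum_{l\leq m}\binom{p}{l}c_l(y)$. It is thus a
polynomial in $p$ of degree at most $m$. For the $2j$ values $0\leq p<j$ and
$i<p\leq i+j$ we obtain shapes of greater height, so that $F_p=0$. Hence
$F_j$ vanishes to order at least $2j=B(s,s')$ at $y=y'$.

Suppose that $a\neq b$, and put $c=-(\alpha_b^{\vee}|\alpha_a)$. In the vacuum
vertex algebra, $f_b(y')^j$ is the field of $f_b[-1]^j\mathbf{1}$. By the
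Serre relation $(\operatorname{ad}f_b)^{c+1}f_a=0$, this vector is
annihilated by $f_a[m]$ for $m\geq c$. So each variable of colour $a$ has a
pole of order at most $c$ at $y'$, and $F_{\nu}$ has a pole of order at most
$ci$ along $y_s=y_{s'}$. Interchanging the two rows and taking the smaller
bound gives $-B(s,s')$.

Thus $G$ is a Laurent polynomial. It is symmetric in rows of equal type, and
so is a linear combination of the $m_J$. Since $F_{\nu}$ is homogeneous of
degree $d-n$ and $\Delta_{\nu}$ of degree $B(J)-n$, each $J$ that occurs has
$E(J)=d$.

Let $S$ be a set of rows, of total length $n_S$. Expand with the currents
belonging to $S$ placed next to $v$. As $M$ has no vectors of negative
degree, every monomial of $F_{\nu}$ has total degree at least $-n_S$ in the
variables of $S$. In the same expansion, every monomial of
$\Delta_{\nu}^{-1}$ has total degree at least $n_S-B(S)$ in these variables.
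So every monomial of $G$ has degree at least $-B(S)$ in them, which is the
inequality $E(S)\geq 0$.

Finally, the $f_a[j]$ commute for fixed $a$. We have $f_a[j]v=0$ for $j>0$
and $f_a[0]^{\la_a+1}v=0$. Hence $f_a(y)^iv$ has a pole of order at most
$\la_a$ at $y=0$. Expanding with $y_s$ as the smallest variable gives
$x_s\geq-\la_a$.
\end{proof}

For a graded space $K$ of functionals of weight $\la-\beta$, let $K_p$
consist of those with $F_{\nu}=0$ for all $\nu$ of height greater than $p$.
The map
\[
\phi\longmapsto\big(F_{\nu}/\Delta_{\nu}\big)_{\nu\text{ of height }p}
\]
embeds $K_p/K_{p-1}$ in a direct sum of spaces of Laurent polynomials, one
for each shape. In this way we regard $\gr K=\bigoplus_pK_p/K_{p-1}$ as a
subspace of the vector space with basis $m_J$, where $J$ is $\la$-admissible
and $m_J$ has degree $E(J)$.

\subsection{Coinvariants of the induced module}

Let $H$ be the space of functionals on $N$ that are supported in weight
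$-\mu$ and vanish on $\p N$. By \eqref{Eq_PBW} they are determined by their
restrictions to $M$, so that the above applies with $\beta=\la+\mu$.

\begin{proposition}\label{Prop_H}
The $m_J$ with $J\in\RC(\mu,\la)$ form a basis of $\gr H$.
\end{proposition}

\begin{proof}
Let $\phi\in H$, and let $\g[t^{-1}]$ act on functionals from the right. Each
degree of $N$ is a finite-dimensional $\g$-module. Since $\phi\,e_a[0]=0$, we
have $\phi\,f_a[0]^{\mu_a+1}=0$. Garland's identity, see
\cite[Lemma~1.3]{CP01}, together with $\phi\,\p=0$, shows that for $p\geq 1$
\[
\sum_{\substack{j_1,\dots,j_p\geq 0\\ j_1+\cdots+j_p=m}}
\phi\,f_a[-j_1]\cdots f_a[-j_p]
\]
is a nonzero multiple of $\phi\,f_a[0]^{p+m}e_a[-1]^m$. It therefore vanishes
when $p+m>\mu_a$.

Split $f_a(y)$ into the commuting parts $\sum_{j\geq 0}f_a[-j]y^{j-1}$ and
$\sum_{j>0}f_a[j]y^{-j-1}$. The $p$th power of the first part, applied to
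$\phi$, has degree at most $\mu_a-2p$ in $y$. The second part has degree at
most $-2$. So $\phi\,f_a(y)^i$ has degree at most $\mu_a-2i$. Now expand
$F_{\nu}$ with $y_s$ as the largest variable. The degree of $\Delta_{\nu}$ in
$y_s$ is $\sum_{s'\in\nu}B(s,s')-2i$. Hence the configurations in
Lemma~\ref{Lem_leading} satisfy \eqref{Eq_bounded}, and $\gr H$ is contained
in the span of the $m_J$ with $J\in\RC(\mu,\la)$.

As a $\g[t^{-1}]$-module, $N$ is induced from the $\g$-module $V(\la)$. So
every $\g$-map $V(\la)\to W(\mu)^{\ast}$ extends to a $\g[t^{-1}]$-map
$N\to W(\mu)^{\ast}$. Evaluation at the generator $w$ gives an element of
$H$, which determines the map. Therefore
\[
[W(\mu):V(\la)^{\ast}]\leq\dim H\leq\abs{\RC(\mu,\la)}.
\]
By Proposition~\ref{Prop_count} both inequalities are equalities.
\end{proof}

\subsection{The level restriction}

\begin{lemma}\label{Lem_level}
A functional $\phi\in H$ factors through $L(\La)$ if and only if $F_{\nu}=0$
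for all shapes $\nu$ that are not restricted.
\end{lemma}

\begin{proof}
The affine $\mathfrak{sl}_2$ attached to $\alpha_a$ acts integrably on
$L(\La)$, with level $t_ak$. Hence \cite{LP85}
\begin{equation}\label{Eq_LP}
f_a(z)^{t_ak+1}=0\quad\text{on }L(\La),
\end{equation}
and the condition is necessary.

Conversely, assume the condition, and put
\[
\Phi=\phi\,U(\g[t^{-1}])=\phi\,U(\n_-[t^{-1}]).
\]
Let $\alpha_a$ be a long simple root, so that $t_a=1$. The function $F_{\nu}$
vanishes for the shape with one row $(a,k+1)$ and all other rows of length
one. Since $V(\la)=U(\n_-)v$, this shows that $\Phi$ annihilates the
coefficients of $f_a(z)^{k+1}V(\la)$. Both $\Phi$ and $V(\la)$ are locally
finite $\g$-modules, and $-\alpha_a$ is conjugate to $\theta$ under the Weyl
group. So $\Phi$ also annihilates the coefficients of
$e_{\theta}(z)^{k+1}V(\la)$, where $e_{\theta}$ and $f_{\theta}$ denote root
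vectors for $\pm\theta$.

Put $l=(\la|\theta)$. The coefficient of $z^{-l}$ in
$e_{\theta}(z)^{k+1}f_{\theta}^lv$ is a nonzero multiple of the singular
vector $v_0=e_{\theta}[-1]^{k+1-l}v$. The kernel of $N\to L(\La)$ is
$U(\g[t^{-1}])v_0$ by \cite[Corollary~10.4]{Kac90}. As $\Phi$ annihilates
$v_0$, the functional $\phi$ vanishes on this kernel.
\end{proof}

Let $H^L\subseteq H$ be the dual of $(L(\La)/\p L(\La))_{-\mu}$. By
Lemma~\ref{Lem_level} it is the term $H_{n^2}$ of the filtration of $H$.
Proposition~\ref{Prop_H} therefore shows that
\begin{equation}\label{Eq_grHL}
\{m_J:J\in\RC(\mu,\la)\cap\Adm^{\leq}\}\text{ is a basis of }\gr H^L.
\end{equation}
Taking graded dimensions proves Theorem~\ref{Thm_Finite}.

\section{Proof of Theorems~\ref{Thm_Main}, \ref{Thm_Twisted} and
\ref{Thm_Principal}}\label{Sec_Pf2}

\subsection{Proof of Theorem~\ref{Thm_Main}}\label{Sec_limit}

Write $L=L(\La)$, and for $\mu\in-\la+Q$ put
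\[
c_{\mu}(q)=\sum_d\dim L_{-\mu,d}\,q^{d-(\mu|\mu)/2k}.
\]
By invariance under the translations in the affine Weyl group, $c_{\mu}$
depends only on $\mu$ modulo $kQ^{\vee}$ \cite[Chapter~12]{Kac90}. In
particular the exponents of all the $c_{\mu}$ have a common lower bound $-C$.

Let $\gamma_0\in Q^{\vee}$ be the sum of the positive coroots. Fix $\mu$ and
put $\mu^{(j)}=\mu+jk\gamma_0$, which is dominant for large $j$. We multiply
\eqref{Eq_finite} for $\mu^{(j)}$ by $q^{-(\mu^{(j)}|\mu^{(j)})/2k}$, and
compute the coefficientwise limit of both sides as $j\to\infty$.

Since $k>0$, each $\g$-weight space of $L$ is a free module over the
symmetric algebra of $t^{-1}\h[t^{-1}]$. Taking coinvariants for
$t^{-1}\h[t^{-1}]$ thus multiplies $c_{\mu}$ by $(q)_{\infty}^r$. The part of
$\n_+[t^{-1}]L$ in weight $-\mu^{(j)}$ comes from the weights
$-\mu^{(j)}-\alpha$ with $\alpha>0$, by operators that do not lower the
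degree. It therefore affects only exponents that are at least
$\min_{\alpha>0}(\mu^{(j)}|\alpha)/k-C$, and this tends to infinity. So the
left-hand side tends to $(q)_{\infty}^rc_{\mu}(q)$.

On the right-hand side, \eqref{Eq_full} shows that the upper bound
\eqref{Eq_bounded} for a full string of colour $a$ is
$\mu^{(j)}_a-(\alpha_a^{\vee}|\wt J)=-\la_a$. Every full string thus has
rigging exactly $-\la_a$. Let $J^{\circ}\in\Adm^{<}$ consist of the strings
of $J$ that are not full, and let $\gamma$ be the sum of $\alpha_a^{\vee}$
over those that are. Then $J$ is determined by $J^{\circ}$, because
\begin{equation}\label{Eq_gamma}
\mu^{(j)}=\wt J^{\circ}-\la+k\gamma.
\end{equation}
By \eqref{Eq_full},
$E(J)=E(J^{\circ})+(\gamma|\wt J^{\circ}-\la)+k(\gamma|\gamma)/2$. Hence
\begin{equation}\label{Eq_exponent}
E(J)-\frac{(\mu^{(j)}|\mu^{(j)})}{2k}
=E(J^{\circ})-\frac{(\wt J^{\circ}-\la|\wt J^{\circ}-\la)}{2k}.
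\end{equation}
By \eqref{Eq_integral}, the part of the right-hand side that is quadratic in
the multiplicities is
\[
\frac12\int_0^k\big\lVert\beta_{J^{\circ}}(u)-k^{-1}\wt J^{\circ}
\big\rVert^2\,du.
\]
This is positive definite, since $\beta_{J^{\circ}}(u)=0$ for $u$ near $k$.
So only finitely many $J^{\circ}\in\Adm^{<}$ give an exponent below any given
bound.

Conversely, take $J^{\circ}\in\Adm^{<}$ with
$\wt J^{\circ}\equiv\la+\mu\pmod{kQ^{\vee}}$, and define $\gamma$ by
\eqref{Eq_gamma}. For large $j$ its coordinates in the basis of simple
coroots are nonnegative. Add the corresponding full strings
$(a,t_ak,-\la_a)$ to $J^{\circ}$. The result lies in $\Adm^{\leq}$ by
Lemma~\ref{Lem_short}. For a string of $J^{\circ}$ of type $(a,i)$, the bound
\eqref{Eq_bounded} is $(t_ak-i)(\alpha_a|\gamma)$ plus a constant independent
of $j$, and so tends to infinity. Thus $J^{\circ}$ occurs for all large $j$.
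We conclude that
\[
(q)_{\infty}^r\,c_{\mu}(q)=
\sum_{\substack{J\in\Adm^{<}\\ \wt J\equiv\la+\mu\ (\mathrm{mod}\ kQ^{\vee})}}
q^{E(J)-(\wt J-\la|\wt J-\la)/2k}.
\]
Multiplying by $\eup^{-\la-\mu}q^{(\mu|\mu)/2k}$ and summing over $\mu$ gives
\eqref{Eq_main}. \qed

\subsection{Proof of Theorem~\ref{Thm_Twisted}}

Let $\hat{\sigma}$ be the automorphism of $\hat{\g}$ that permutes its
Chevalley generators according to $\sigma$. Since $\La$ is $\sigma$-invariant,
$\hat{\sigma}$ acts on $L=L(\La)$, fixing $v$. The theorem of Fuchs,
Schellekens and Schweigert \cite{FSS96} states that
\[
\eup^{-\bar{\La}}\ch L(\bar{\La})
=\sum_{\kappa=\sigma\kappa}\sum_d
\tr\big(\hat{\sigma}\,\big|\,L_{\kappa,d}\big)\,\eup^{\kappa-\la}q^d.
\]
It also shows that these traces are invariant under the elements of the
affine Weyl group of $\hat{\g}$ that commute with $\sigma$, and in particular
under translation by any $\gamma=\sigma\gamma\in Q^{\vee}$.

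We first claim that for dominant $\mu=\sigma\mu$,
\begin{equation}\label{Eq_trace}
\sum_d\tr\big(\hat{\sigma}\,\big|\,(L/\p L)_{-\mu,d}\big)\,q^d
=\sum_{\substack{J\in\RC(\mu,\la)\cap\Adm^{\leq}\\ \sigma J=J}}q^{E(J)}.
\end{equation}
Let $\sigma$ act on $\hat{\g}$ by $y[j]\mapsto\sigma(y)[j]$, and on $L$ so as
to fix $v$. On correlation functions it acts by relabelling the colours, and
it preserves the height of a shape. So it permutes the basis \eqref{Eq_grHL}
up to signs, and these signs come from $\Delta_{\nu}$.

If $\g\neq\A_{2n}$, then $\sigma(f_{\theta})=f_{\theta}$, see
\cite[Chapter~8]{Kac90}, so that $\hat{\sigma}=\sigma$. We may choose a
$\sigma$-invariant orientation of the Dynkin diagram, and then there are no
signs.

If $\g=\A_{2n}$, then $\sigma(f_{\theta})=-f_{\theta}$, so that
$\hat{\sigma}=(-1)^d\sigma$ in degree $d$. Choose an orientation that is
$\sigma$-invariant except on the middle edge. For $J=\sigma J$, the map
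$\sigma$ multiplies $m_J$ by $(-1)^e$, where $e$ is the sum of $\min(i,j)$
over all pairs of strings of types $(n,i)$ and $(n+1,j)$. This edge
contributes $-e$ to $E(J)$, and all other contributions occur in pairs
exchanged by $\sigma$. Hence $e\equiv E(J)\pmod 2$, and $\hat{\sigma}$ fixes
$m_J$. In both cases \eqref{Eq_trace} follows.

Now repeat Section~\ref{Sec_limit} with traces in place of dimensions,
starting from \eqref{Eq_trace}. This is possible because $\gamma_0$ is
$\sigma$-invariant. The trace of $\hat{\sigma}$ on the symmetric algebra of
$t^{-1}\h[t^{-1}]$ is $1/\Pi$; for $\A_{2n}$ the sign $(-1)^d$ has no effect,
as every orbit has size two. By \eqref{Eq_gamma}, the configuration $J$ is
$\sigma$-invariant if and only if $J^{\circ}$ is, and then so is $\gamma$.
This gives \eqref{Eq_twisted}. \qed

\subsection{Proof of Theorem~\ref{Thm_Principal}}

Let $M'\subseteq M$ be the submodule generated by the coefficients of the
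$f_a(z)^{t_ak+1}M$. Let $K'$ be the space of functionals on $M$ that vanish
on $M'$, and $K$ the space of those that factor through $P(\La)$. Both are
graded by weight, and $K\subseteq K'$ by \eqref{Eq_LP}. An element of $K'$
has $F_{\nu}=0$ unless $\nu$ is restricted. By Lemma~\ref{Lem_leading},
$\gr K'$ is therefore contained in the span of the $m_J$ with
$J\in\Adm^{\leq}$. Both assertions of the theorem will follow once we show
that all these $m_J$ lie in $\gr K$.

The subspace $P(\La)$ is stable under $\hat{\n}_-$ and under $t\h[t]$, so $K$
is stable under composition with these operators. Composition with $h[m]$,
for $h\in\h$ and $m>0$, multiplies $F$ by $-\sum_j\alpha_{a_j}(h)z_j^m$. So
$K$ is closed under multiplication of $F$ by power sums in the variables of
any one colour.

Call a configuration \emph{frozen} if each of its full strings has rigging
$-\la_a$. Suppose that $J\in\Adm^{\leq}$ is frozen, that it has a full string
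$s_0$ of colour $a$, and that $m_J$ is the image in $\gr K$ of $\phi\in K$.
Let $F'(z)$ be the constant term in $w$ of the expansion at $w=\infty$ of
\[
w^{\la_a}\prod_j(w-z_j)^{-(\alpha_a^{\vee}|\alpha_{a_j})}\,
\phi\Big(f_a(w)^{t_ak}\prod_jf_{a_j}(z_j)\,v\Big).
\]
By the preceding paragraph, $F'$ is the correlation function of an element of
$K$. When the $z_j$ are specialised according to a restricted shape,
\eqref{Eq_full} shows that the first product over $j$ becomes
$\prod_s(w-y_s)^{-B(s_0,s)}$. Up to sign, this cancels the factors of
$\Delta_{\nu}$ that involve $w$. Moreover, adding a full row increases the
heights of all restricted shapes by the same amount. So the image of $F'$ in
$\gr K$ is $\pm m_{J\setminus\{s_0\}}$.

We saw in Section~\ref{Sec_limit} that, after the addition of sufficiently
many suitable full strings, any $J^{\circ}\in\Adm^{<}$ becomes a frozen member
of some $\RC(\mu,\la)\cap\Adm^{\leq}$. The number of full strings of each
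colour can be made as large as we like. Elements of $H^L$ restrict to
elements of $K$. By \eqref{Eq_grHL} and the removal of full strings just
described, $m_J\in\gr K$ for every frozen $J\in\Adm^{\leq}$.

Finally, fix a restricted shape $\nu$, and let $I$ be the span of the $m_J$
with $J\in\Adm^{\leq}$ frozen and of shape $\nu$. Raising riggings preserves
$\la$-admissibility, so $I$ is closed under multiplication by power sums in
the variables of any one type that is not full. The component of $\gr K$ of
shape $\nu$ contains $I$, and is closed under multiplication by
$\sum_si_sy_s^m$, summed over all rows of a given colour, where $i_s$ is the
length of $s$. By induction on the number of factors, it contains the product
of $I$ with any product of power sums in the variables of the full rows of
each colour. By Lemma~\ref{Lem_short}, these products span the same space as
the $m_J$ with $J\in\Adm^{\leq}$ of shape $\nu$. \qed

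\end{document}
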